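\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{criterion}{Criterion A}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\OK}{\mathcal O}
\newcommand{\An}{\mathcal A}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Linearizability in positive characteristic]{A necessary and sufficient condition for linearizability over non-Archimedean fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Herman and Yoccoz \cite{HY83}, irrationally indifferent fixed points over non-Archimedean fields of characteristic $0$ are linearizable. This fails in characteristic $p$, where Ren \cite{Ren20} gave a sufficient condition for non-linearizability.

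We give a condition that is both necessary and sufficient (Criterion~A): the formal conjugacy either diverges or satisfies an explicit bound on every coefficient. We then prove that a linearizable polynomial whose multiplier has small divisors must be postcritically finite.

It follows that Lindahl's conjecture on linearizable polynomials holds in all degrees less than $p$, and that non-linearizable polynomials are open and dense, as Herman expected. We also show that Lindahl's conjecture is false in general, in every positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f(z)=z(\lambda+\sum_{i\ge1}a_iz^i)$ be a power series with positive radius of convergence over a complete valued field, where $\lambda$ is neither zero nor a root of unity. There is a unique formal series
\[
h(z)=z\Big(1+\sum_{n\ge1}b_nz^n\Big)\quad\text{with}\quad h\circ f=\lambda h,
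\]
and $f$ is called \emph{linearizable} when $h$ has positive radius of convergence.

Over $\mathbb C$, Siegel \cite{Sie42} and Brjuno \cite{Brj71} found arithmetic conditions on $\lambda$ that force $h$ to converge. Yoccoz \cite{Yoc95} proved that Brjuno's condition is necessary for quadratic polynomials, and a recent preprint of Dudko, Luo and Zhang \cite{DLZ26} treats all polynomials. Herman and Yoccoz \cite{HY83} carried Siegel's theorem over to non-Archimedean fields, which settles the problem for such fields in characteristic $0$. In positive characteristic their theorem leaves the following multipliers.

\begin{notation}\label{n:main}
Throughout, $\K$ is a complete non-Archimedean field of characteristic $p>0$. The multiplier $\lambda\in\K$ is not a root of unity, and $|1-\lambda^q|<1$ for some $q\ge1$, which we take minimal. The series $f$ is not linear, and $f^{\circ n}$ is its $n$-th iterate. We put $R(f):=\inf_i|a_i|^{-1/i}$.
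\end{notation}

Herman \cite{Her87} conjectured that $h$ usually diverges in this situation, even for polynomials. Lindahl proved divergence when $q=1$ for $\lambda z+z^2$ with $p$ odd \cite{Lin04} and for $\lambda z+z^{p+1}$ \cite{Lin10}. He also showed in \cite{Lin10} that $h$ converges whenever all non-linear monomials of $f$ have degree divisible by $p$. The expected picture was the following; see also the open problem in \cite[\S2.1]{Lin10}.

\begin{conjecture}[{\cite[Conjecture 2.2]{Lin04}}; see \cite{Ren20}]\label{conj}
Let $q=1$. A polynomial $f$ is linearizable if and only if all its non-linear monomials have degree divisible by $p$.
\end{conjecture}

The strongest earlier results known to us are due to Ren. For $q=1$ he introduced a condition called $k$-dominance, proved that it implies non-linearizability \cite[Criterion $\bigstar$]{Ren20}, and verified it for three families.

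\begin{theorem}[\cite{Ren20}]\label{t:ren}
Let $q=1$ and $a\neq0$. The following are not linearizable:
\begin{enumerate}
\item $\lambda z+az^{n+1}$, if $p\nmid n+1$;
\item $\lambda z+az^2+bz^p$, if $p\ge5$;
\item $\lambda z+az^2+bz^3$, if $p\ge5$ and $1\le|1-b/a^2|\ne|1-\lambda|^{-1}$.
\end{enumerate}
\end{theorem}

Checking $k$-dominance takes a separate computation for each family, and the remaining cubic polynomials were left open in \cite{Ren20}.

Our first result, Criterion~A in \S\ref{s:statement}, characterizes linearizability for every $q$. It says that if $h$ converges at all, then it is an automorphism of the largest open disc about $0$ in $\{|z|<R(f)\}$ with no other periodic point. For $q=1$ it gives
\[
f\text{ is linearizable}\iff |b_n|^{1/n}\le\sup_{i\ge1}\Big|\frac{a_i}{1-\lambda}\Big|^{1/i}\quad\text{for all }n\ge1.
\]
Thus a single coefficient above this bound proves divergence, and every divergent $h$ has such a coefficient. The $p$-adic situation is different: there the linearization disc can end before the nearest cycle \cite{Lin13}.

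Linearizability also constrains the cycles outside the linearization disc.

\begin{theorem}\label{t:mult}
Suppose $f$ is linearizable. If $q\mid N$ and $x\in\overline\K$ is a fixed point of $f^{\circ N}$ with $|x|<R(f)$, then $(f^{\circ N})'(x)=(\lambda^N)^\alpha$ for some $\alpha\in\Zp^\times$.
\end{theorem}

For polynomials this leads to a purely algebraic obstruction.

\begin{theorem}\label{t:pcf}
A linearizable polynomial $f$ is postcritically finite: every zero of $f'$ in $\overline\K$ has finite forward orbit.
\end{theorem}

These two theorems decide many families without computing any $b_n$.

\begin{theorem}\label{t:families}
For every $q$, a polynomial $f$ is non-linearizable in each of the following cases:
\begin{enumerate}
\item $\deg f<p$, or more generally $f$ is a composition of polynomials of degree less than $p$;
\item $f\in z\K[z^p]$;
\item $f=\lambda z+az^{n+1}$ with $a\ne0$ and $p\nmid n+1$.
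\end{enumerate}
\end{theorem}

Part (1) proves Conjecture~\ref{conj} in all degrees below $p$, and so for all cubic polynomials when $p\ge5$. Part (2) contains \cite[Conjecture 4.1]{Lin10}, which concerns $\lambda z+az^{p+1}$ with $q>1$. Part (3) removes the hypothesis $q=1$ from Theorem~\ref{t:ren}(1). We also confirm Herman's prediction for polynomials in the following form.

\begin{theorem}\label{t:generic}
Fix $\lambda$ and $d\ge3$. The tuples $(a_1,\dots,a_{d-1})$ for which $z(\lambda+\sum_{i<d}a_iz^i)$ is non-linearizable form a dense open subset of $\K^{d-1}$.
\end{theorem}

For odd $p$, the degree bound in Theorem~\ref{t:families}(1) is exactly where Conjecture~\ref{conj} stops being true.

\begin{theorem}\label{t:counter}
Let $q=1$. If $p$ is odd, then $z(\lambda^{1/2}+z^{(p-1)/2})^2$ is linearizable. If $p=2$, then $z(\lambda^{1/3}+z)^3$ is linearizable. Hence Conjecture~\ref{conj} is false for every $p$.
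\end{theorem}

We do not obtain a full list of the linearizable polynomials. Postcritically finite polynomials can move in families in characteristic $p$ (see \cite{Ing26}), and $\lambda z+z^{p+1}$ shows that the converse of Theorem~\ref{t:pcf} fails.

\section{Preliminaries}\label{s:prelim}

Enlarging $\K$ does not affect $h$. It creates no new periodic points in $\{|z|<R(f)\}$ beyond those in $\overline\K$, by Weierstrass preparation. Until the end of \S\ref{s:pcf} we therefore assume that $\K$ is algebraically closed with $|\K^\times|=\mathbb R_{>0}$. Let $\OK$ be its valuation ring and $U$ its open unit disc.

We call $f$ \emph{normalized} if $f\in\OK[\![z]\!]$ and $|1-\lambda|<1$. Such an $f$ is an isometric bijection of $U$, and $f'$ has no zero in $U$. Any $f$ becomes normalized if we rescale $z$ so that $R(f)=1$ and then pass to $f^{\circ q}$. The second step changes neither $h$ nor the set of periodic points in $U$. In the rest of this section $f$ is normalized.

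\begin{notation}
\leavevmode
\begin{enumerate}
\item Put $\mu:=\lambda-1$, and let $\val$ be the valuation of $\K$ with $\val(\mu)=1$. Then $\val(1-\lambda^j)$ is the largest power of $p$ dividing $j$.
\item For $\varphi=\sum c_nz^n$ and $s\ge0$, put $v_s(\varphi):=\inf_n(\val(c_n)+ns)$.
\item Let $\An$ be the ring of series converging on $U$, that is, those with $v_s(\varphi)>-\infty$ for all $s>0$. Each $v_s$ with $s>0$ is a valuation on $\An$.
\item Let $T$ be the $\K$-linear operator $\varphi\mapsto\varphi\circ f$ on $\K[\![z]\!]$.
\end{enumerate}
\end{notation}

Lindahl and Rivera-Letelier \cite{LRL16} proved that $0$ is isolated among the periodic points. We need the following form of this fact.

\begin{lemma}\label{l:free}
If $s\ge0$ and $\val(a_i)+is\ge1$ for all $i$, then $f$ has no periodic point $x\ne0$ with $\val(x)>s$.
\end{lemma}

\begin{proof}
We have $v_s(f-z)\ge s+1$, so $v_s((T-1)z^n)\ge ns+1$ for all $n$. Thus $T-1$ raises $v_s$ by at least $1$. Since $f^{\circ p^k}-z=(T-1)^{p^k}z$, we get $v_s(f^{\circ p^k}-z)\ge s+p^k$. The linear term of $f^{\circ p^k}-z$ is $\mu^{p^k}z$, so it strictly dominates at any $x\neq0$ with $\val(x)>s$. Hence $f^{\circ p^k}(x)\ne x$. Finally, the minimal period of any periodic point in $U$ is a power of $p$ \cite[Lemma 2.1]{LRL16}.
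\end{proof}

Our main tool is Newton interpolation of the iterates of $f$ at the nodes $1,\lambda,\lambda^2,\dots$. It is a multiplicative version of the Mahler expansion used by Poonen \cite{Poo14}; for the corresponding basis see \cite{Con00}.

\begin{notation}
For $m\ge0$ put
\[
P_m(t):=\prod_{j=0}^{m-1}(t-\lambda^j),\qquad E_m(t):=\frac{P_m(t)}{P_m(\lambda^m)},\qquad E_m(1+\eps)=:\sum_{n\ge0}e_{m,n}\eps^n.
\]
\end{notation}

\begin{lemma}\label{l:newton}
For all integers $i,n\ge0$:
\begin{enumerate}
\item $\binom in=\sum_{m=0}^ie_{m,n}P_m(\lambda^i)$ in $\K$;
\item $\val(P_m(\lambda^i))\ge\frac14m\log_pm$ for $m\ge1$;
\item $\val(e_{m,n})\ge-mn$ for $m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $G_{i,m}:=E_m(\lambda^i)$ is a Gaussian binomial coefficient. It vanishes for $i<m$ and satisfies $G_{i+1,m}=G_{i,m-1}+\lambda^mG_{i,m}$, so it lies in $\OK$.

(1) Since $tP_m=P_{m+1}+\lambda^mP_m$, induction on $i$ gives
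\[
t^i=\sum_mG_{i,m}P_m(t)=\sum_mP_m(\lambda^i)E_m(t).
\]
Put $t=1+\eps$ and compare coefficients.

(2) As $G_{i,m}\in\OK$, the left side is at least
\[
\val(P_m(\lambda^m))=\sum_{j=1}^m\val(1-\lambda^j)=m+\sum_{l\ge1}(p^l-p^{l-1})\Big\lfloor\frac m{p^l}\Big\rfloor\ge m+\frac m4\lfloor\log_pm\rfloor .
\]

(3) Up to a factor in $\OK^\times$,
\[
E_m(1+\eps)=\frac{\eps}{1-\lambda^m}\prod_{j=1}^{m-1}\Big(1+\frac{\eps}{1-\lambda^j}\Big),
\]
and $\val(1-\lambda^j)\le m$ for $1\le j\le m$.
\end{proof}

\begin{notation}
Put $A_m:=P_m(T)z\in\OK[\![z]\!]$, and define $\xi_n\in\K[\![z]\!]$ by
\[
\Phi(\eps,z):=h^{-1}\big((1+\eps)h(z)\big)=\sum_{n\ge0}\xi_n(z)\eps^n .
\]
\end{notation}

Note that $\xi_0=z$. Write $z=\sum_{i\ge1}\beta_ih^i$, so that $\beta_1=1$. Since $Th^i=\lambda^ih^i$, we have
\begin{equation}\label{e:eigen}
A_m=\sum_{i\ge1}\beta_iP_m(\lambda^i)h^i,\qquad \xi_n=\sum_{i\ge1}\beta_i\binom inh^i .
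\end{equation}
In particular $z^m$ divides $A_m$, and $z^n$ divides $\xi_n$.

\section{Linearizability criterion}

In \S\ref{s:statement} we state the criterion together with two properties, called ``decay'' and ``continuation''. In \S\ref{s:critproof} we derive the criterion from continuation, and in \S\ref{s:cont} we derive continuation from decay. The decay property is proved in \S\ref{s:decay}.

\subsection{Linearizability criterion}\label{s:statement}

Let $r(f)$ be the largest $r\le R(f)$ such that $f$ has no periodic point $x$ with $0<|x|<r$. It is positive, by Lemma~\ref{l:free} with $s=1$ applied after normalization.

\begin{criterion}
For $f$ as in Notation~\ref{n:main}, the following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is linearizable;
\item[(b)] $\log^+|b_n|=o(n\log n)$;
\item[(c)] $|b_n|\le r(f)^{-n}$ for all $n\ge1$.
\end{enumerate}
If $q=1$, they are also equivalent to
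\begin{enumerate}
\item[(d)] $|b_n|^{1/n}\le\sup_{i\ge1}|a_i/(1-\lambda)|^{1/i}$ for all $n\ge1$.
\end{enumerate}
\end{criterion}

For $q>1$ one can apply (d) to $f^{\circ q}$. As an example, let $q=1$ and $f=\lambda z+z^{p+1}$. Then $|b_p|=|\mu|^{-p}>|\mu|^{-1}$, so the first non-linear term of $h$ already proves divergence. More generally, in the notation of \cite[\S3.2]{Ren20}, a $k$-dominant series has a coefficient with
\[
\val(b_n)/n=M_k/u<M_0/u\le\inf_i(\val(a_i)-1)/i .
\]
So $k$-dominance is one way in which (d) can fail.

\begin{proposition}[Decay property]\label{p:decay}
If $f$ is normalized and satisfies \textup{(b)}, then $v_s(A_m)/m\to\infty$ as $m\to\infty$, for every $s>0$.
\end{proposition}

\begin{proposition}[Continuation property]\label{p:cont}
If $f$ is normalized and satisfies \textup{(b)}, then $\xi_n\in\An$ for all $n$. Moreover, for every power $Q>1$ of $p$ there is $H\in1+z\K[\![z]\!]$ such that
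\[
g_Q(z):=h(z)H(z^Q)\in\An .
\]
\end{proposition}

\subsection{Proof of the criterion assuming Proposition~\ref{p:cont}}\label{s:critproof}

All four conditions are invariant under rescaling, so let $R(f)=1$. The implications (c)$\Rightarrow$(a)$\Rightarrow$(b) and (d)$\Rightarrow$(a) are clear. If $q=1$, put $s:=\sup_i(1-\val(a_i))/i$, which is non-negative because $R(f)=1$. Lemma~\ref{l:free} gives $r(f)^{-1}\le|\mu|^{-s}=\sup_i|a_i/\mu|^{1/i}$. So (c) implies (d).

It remains to prove that (b) implies (c). Fix $0<r<r(f)$, let $\Delta$ be the closed disc $\{|z|\le r\}$, and replace $f$ by $f^{\circ q}$. Let $Q>1$ be a power of $p$ and $g=g_Q$. The series
\[
g^{Q-1}\cdot(g\circ f)=\lambda\,h(z)^Q\,H(z^Q)^{Q-1}H(f(z)^Q)
\]
lies in $\An\cap\K[\![z^Q]\!]$. As $\K$ is perfect, it is the $Q$-th power of an element of $\An$. Since $f'$ has no zero, we obtain
\[
\ord_{f(x)}g\equiv\ord_xg\pmod Q\qquad(x\in U).
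\]

A point $x\in\Delta\setminus\{0\}$ is not periodic and $f$ is injective, so the orbit of $x$ is an infinite subset of $\Delta$. But $g$ has finitely many zeros in $\Delta$. Hence $Q\mid\ord_xg$. By Weierstrass preparation,
\[
g=z\,W^Q\,u,
\]
where $W$ is a polynomial with $W(0)=1$, and $u=1+\sum u_nz^n$ converges and has no zero on $\Delta$. In particular $|u_n|r^n\le1$. Now $u\equiv g/z\equiv h/z\pmod{z^Q}$, so $|b_n|r^n\le1$ for $n<Q$. Letting $Q\to\infty$ and $r\to r(f)$ gives (c). \qed

\subsection{Proof of Proposition~\ref{p:cont} assuming Proposition~\ref{p:decay}}\label{s:cont}

By \eqref{e:eigen} and Lemma~\ref{l:newton}(1) we have the $z$-adically convergent expansion
\[
\xi_n=\sum_{m\ge0}e_{m,n}A_m .
\]
Fix $n$ and $s>0$. By Lemma~\ref{l:newton}(3) and Proposition~\ref{p:decay},
\[
v_s(e_{m,n}A_m)\ge v_s(A_m)-mn\longrightarrow\infty .
\]
Therefore $\xi_n\in\An$.

The functions $i\mapsto\binom in\bmod p$ with $0\le n<Q$ have period $Q$, because $(1+\eps)^Q=1+\eps^Q$. Their values at $i=0,\dots,Q-1$ form a unitriangular matrix, so they span all functions $\mathbb Z/Q\mathbb Z\to\Fp$. By \eqref{e:eigen}, the series
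\[
g_Q:=\sum_{i\equiv1\bmod Q}\beta_ih^i
\]
is thus a linear combination of $\xi_0,\dots,\xi_{Q-1}$, and lies in $\An$. Finally $g_Q/h$ is a power series in $h^Q$, hence in $z^Q$, with constant term $1$. \qed

\section{Proof of the decay property}\label{s:decay}

The high-order coefficients of $A_m$ are controlled by integrality. The low-order ones are very small by Lemma~\ref{l:newton}(2), which expresses the failure of Brjuno's condition.

\begin{proof}[Proof of Proposition~\ref{p:decay}]
Put
\[
\gamma(n):=\max\Big\{0,\ \max_{1\le i\le n}\frac{-\val(b_i)}i\Big\}.
\]
This function is non-decreasing, and $\gamma(n)=o(\log n)$ by (b). If $\val(\theta)=\gamma(n)$, then $\theta^{-1}h(\theta z)$ has linear coefficient $1$ and is integral modulo $z^{n+1}$. Its compositional inverse and its powers are then also integral modulo $z^{n+1}$. So for $i\le n$ we have $\val(\beta_i)\ge-(i-1)\gamma(n)$, and the coefficient of $z^n$ in $h^i$ has valuation at least $-(n-i)\gamma(n)$.

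Write $A_m=\sum_nc_{m,n}z^n$. From \eqref{e:eigen}, Lemma~\ref{l:newton}(2) and $A_m\in\OK[\![z]\!]$ we get
\[
\val(c_{m,n})\ge\max\big\{0,\ \tfrac14m\log_pm-n\gamma(n)\big\}.
\]
Fix an integer $L\ge1$. We use the first bound for $n\ge Lm$ and the second for $n<Lm$. This gives
\[
\frac{v_s(A_m)}m\ge\min\big\{Ls,\ \tfrac14\log_pm-L\gamma(Lm)\big\}.
\]
The right side equals $Ls$ for large $m$, and $L$ is arbitrary.
\end{proof}

\section{Proof of Theorem~\ref{t:mult}}

\subsection{The invariant vector field}

In this subsection $f$ is normalized and linearizable.

\begin{notation}
Put $X:=\xi_1\in\An$, and
\[
X_k:=\frac{f^{\circ p^k}(z)-z}{\mu^{p^k}},\qquad \chi(s):=s-v_s(X)\quad(s>0).
\]
\end{notation}

Since $X=z+O(z^2)$, the function $\chi$ is continuous, non-negative and non-increasing, and it vanishes for large $s$. The next lemma shows that $X$ is an analogue of the iterative logarithm of Lubin \cite{Lub94} and Rivera-Letelier \cite{RL03}.

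\begin{lemma}\label{l:field}
The zeros of $X$ in $U$ are simple. Moreover, if $s>0$ and $p^k>2\chi(s)$, then
\[
v_s(X_k-X)\ge v_s(X)+p^k-2\chi(s).
\]
\end{lemma}

\begin{proof}
Let $g=g_Q$. Since $\Phi^Q\equiv z^Q\pmod{\eps^Q}$, we have
\begin{equation}\label{e:flow}
g(\Phi(\eps,z))\equiv(1+\eps)g(z)\pmod{\eps^Q}.
\end{equation}
The coefficient of $\eps$ gives $Xg'=g$. As $\ord_xg'\ge\ord_xg-1$, the zeros of $X$ are simple.

We claim that
\begin{equation}\label{e:xi}
v_s(\xi_n)\ge s-(2n-1)\chi(s)\qquad(n\ge1).
\end{equation}
For $n=1$ this is the definition of $\chi$. Let $n\ge2$ and take $Q>n$. Write $g(z+y)=\sum_ig^{[i]}(z)y^i$, so that $v_s(g^{[i]})\ge v_s(g)-is$. The coefficient of $\eps^n$ in \eqref{e:flow} gives
\[
g'\xi_n=-\sum_{i=2}^ng^{[i]}\sum_{\substack{n_1+\dots+n_i=n\\ n_j\ge1}}\xi_{n_1}\cdots\xi_{n_i}.
\]
By induction, each term on the right has $v_s$ at least $v_s(g)-(2n-i)\chi(s)\ge v_s(g)-(2n-2)\chi(s)$. On the left, $Xg'=g$ gives $v_s(g')=v_s(g)-s+\chi(s)$. This proves \eqref{e:xi}.

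Finally $f^{\circ p^k}(z)=\Phi(\mu^{p^k},z)$, so $X_k-X=\sum_{n\ge2}\mu^{(n-1)p^k}\xi_n$. By \eqref{e:xi}, the $n$-th term has $v_s$ at least $v_s(X)+(n-1)(p^k-2\chi(s))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mult}]
After rescaling and replacing $f$ by $f^{\circ N}$, we may assume that $f$ is normalized and that $x\in U\setminus\{0\}$ is fixed. Put $\rho:=f'(x)$ and $s:=\val(x)$.

Since $(T^jz)'(x)=\rho^j$, we have $A_m'(x)=P_m(\rho)$. By Proposition~\ref{p:decay},
\[
\frac1m\sum_{j=0}^{m-1}\val(\rho-\lambda^j)\ge\frac{v_s(A_m)-s}m\longrightarrow\infty .
\]
So $\rho$ lies in the closure of $\{\lambda^j\}_{j\ge0}$, which is the compact group $\lambda^{\Zp}$. Write $\rho=\lambda^\alpha$.

We have $X_k(x)=0$ and $X_k'(x)=((\lambda^\alpha-1)/\mu)^{p^k}$. If $p\mid\alpha$, the latter tends to $0$. Since $v_s(X_k-X)\to\infty$, this would make $x$ a multiple zero of $X$, contrary to Lemma~\ref{l:field}.
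\end{proof}

\subsection{Counting periodic points}

The proof of Theorem~\ref{t:pcf} needs many more than $N\log N$ points of period $N$. They are supplied by the following estimate.

\begin{proposition}\label{p:count}
Let $f$ be a linearizable polynomial with $q=1$. There is $\kappa>0$ such that, for all $k\ge1$, the polynomial $f^{\circ p^k}$ has at least $\kappa(5p/4)^k$ distinct fixed points with multiplier in $\lambda^{\Zp}\setminus\{1\}$.
\end{proposition}

\begin{proof}
Rescale so that $\max_i|a_i|=1$. Then $f$ is normalized and its reduction has degree at least $2$, so $f^{\circ p^k}-z$ has non-zero reduction. The function
\[
\psi_k(s):=v_s(f^{\circ p^k}-z)-s\qquad(s\ge0)
\]
is continuous and concave, with $\psi_k(0)=0$. Its right derivative at $0$ is the number $i_k$ of non-zero roots of $f^{\circ p^k}-z$ in $U$, counted with multiplicity. By Theorem~\ref{t:mult} these roots have multiplier in $\lambda^{\Zp}\setminus\{1\}$, so they are simple. It suffices to bound $i_k$ from below.

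By Lemma~\ref{l:field},
\[
\psi_k(s)=p^k-\chi(s)\quad\text{whenever }\chi(s)<p^k/2 .
\]
If $\chi$ were bounded, this would contradict $\psi_k(0)=0$ for large $k$. So there are $s_1>s_2>\dots>0$ with $\chi(s_k)=p^{k-1}/3$. Then
\[
\psi_k(s_k)\ge\tfrac56p^k,\qquad\psi_k(s_{k+1})=\tfrac23p^k .
\]
By concavity $\psi_k(s)/s$ is non-increasing, so $s_{k+1}\le\frac45s_k$. Hence
\[
i_k\ge\frac{\psi_k(s_k)}{s_k}\ge\frac{5p^k}{6s_1}\Big(\frac54\Big)^{k-1}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{t:pcf}}\label{s:pcf}

We show that the points of Proposition~\ref{p:count} are $S$-integral relative to each critical point, and compare this with their equidistribution. This is the strategy used for cases of Ih's conjecture by Baker, Ih and Rumely \cite{BIR08} and by Petsche \cite{Pet08}. Its usual difficulty is that periodic points may come very close to the given point. Here the multipliers limit how close they come, and Proposition~\ref{p:count} makes the resulting error negligible.

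Let $f$ be a linearizable polynomial. Critical points of $f$ are critical for $f^{\circ q}$, so we may assume $q=1$. After rescaling, $f$ is monic of degree $d\ge2$. Fix a critical point $c$.

\subsection{Integrality}

Let $F_0\subset\K$ be the field generated over $\Fp$ by the coefficients and the critical points of $f$. Let $\Lambda$ be the group of elements of $\lambda^{\Zp}$ that are algebraic over $F_0$. The next lemma is a special case of a result of \cite{AMP88}.

\begin{lemma}\label{l:rank}
There is a finitely generated subgroup $\Gamma\subset\Lambda$ that contains a positive power of each element of $\Lambda$.
\end{lemma}

\begin{proof}
The ring $\Fp[\![\mu]\!]/(\mu^{p^k})$ has basis $1,\lambda,\dots,\lambda^{p^k-1}$, and $\lambda^{p^k}=1$ in it. Taking $k$ large shows that distinct elements of $\lambda^{\Zp}$ are linearly independent over $\Fp$. So multiplicatively independent elements of $\Lambda$ are algebraically independent over $\Fp$, and their number is at most the transcendence degree of $F_0$. Let $\Gamma$ be generated by a maximal such family.
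\end{proof}

The finitely generated field $F:=F_0(\Gamma)$ is the function field of a normal projective variety $V$ over $\Fp$. Each prime divisor $w$ of $V$ defines an absolute value by $\log|a|_w=-\deg(w)\ord_w(a)$. These satisfy the product formula $\sum_w\log|a|_w=0$ for $a\in F^\times$ \cite[\S1.4]{BG06}. We fix an extension of each $|\cdot|_w$ to the algebraic closure $\overline F\subset\K$.

Choose a finite set $S$ of prime divisors and a real number $B\ge2$ such that:
\begin{itemize}
\item for $w\notin S$, the coefficients and critical points of $f$ have $|\cdot|_w\le1$, and the elements of $\Gamma$ have $|\cdot|_w=1$;
\item for $w\in S$, the coefficients and critical points of $f$ have $|\cdot|_w\le B$.
\end{itemize}
Put $B_w:=B$ for $w\in S$ and $B_w:=1$ otherwise. Then
\begin{equation}\label{e:escape}
|f(z)|_w=|z|_w^d\quad\text{if }|z|_w>B_w .
\end{equation}
In particular every periodic point $x$ has $|x|_w\le B_w$.

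\begin{notation}
For $k\ge1$ put $N:=p^k$. Let $Z$ be the set of fixed points $x\in\overline F$ of $f^{\circ N}$ such that $(f^{\circ N})'(x)$ differs from $1$ and has a positive power in $\Gamma$. Put $D:=\#Z$.
\end{notation}

By Proposition~\ref{p:count} and Lemma~\ref{l:rank} we have $D\ge\kappa(5p/4)^k$. Hence
\begin{equation}\label{e:many}
\frac{N\log D}{D}\longrightarrow0\qquad(k\to\infty).
\end{equation}

\begin{lemma}\label{l:integral}
With $C:=d\cdot\#S\cdot\log B$, we have:
\begin{enumerate}
\item $\log|x-c|_w\ge-CN$ for all $x\in Z$ and $w\in S$;
\item $\sum_{w\in S}\sum_{x\in Z}\log|x-c|_w=0$;
\item $\sum_{w\in S}\sum_{x\ne x'\in Z}\log|x-x'|_w\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in Z$ and $\rho:=(f^{\circ N})'(x)$. By the chain rule, $\rho$ is a product of at most $dN$ factors. Each factor is either the leading coefficient of $f'$ or the difference of a periodic point and a critical point, so it has $|\cdot|_w\le B_w$. One of the factors is $x-c$.

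A power of $\rho$ lies in $\Gamma$. So $|\rho|_w=1$ for $w\notin S$, and $\sum_{w\in S}\log|\rho|_w=0$. The second fact gives (1). The first gives $|x-c|_w=1$ for $w\notin S$.

The set $Z$ consists of simple roots of $f^{\circ N}-z$ and is stable under conjugation over $F$. So $\prod_x(x-c)$ and $\prod_{x\ne x'}(x-x')$ lie in $F^\times$. Outside $S$ the first is a unit and the second is integral. The product formula now gives (2) and (3).
\end{proof}

\subsection{Key estimate}

Put $G_w(c):=\lim_{m\to\infty}d^{-m}\log^+|f^{\circ m}(c)|_w$. By \eqref{e:escape} this limit exists, and it is positive exactly when some iterate of $c$ has $|\cdot|_w>B_w$. The following proof is an elementary version of the energy method of Favre and Rivera-Letelier \cite{FRL06}, in which we also keep track of close pairs of points.

\begin{lemma}\label{l:key}
For every $w\in S$,
\[
\liminf_{k\to\infty}\frac1D\sum_{x\in Z}\log|x-c|_w\ge G_w(c).
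\]
\end{lemma}

\begin{proof}
Let $m$ be the least integer with $d^m\ge D$, and put $\eta:=B^{-dm}$. Then $\log(B/\eta)=O(\log D)$. All implied constants are independent of $k$.

\smallskip
\noindent\textbf{Step I: a pairing.}
Let $w\in S$ and write $|\cdot|=|\cdot|_w$. For finitely supported real measures on $\{z\in\overline F:|z|\le B\}$, put
\[
\langle\nu,\nu'\rangle:=\iint\log\max\{|z-z'|,\eta\}\,d\nu(z)\,d\nu'(z').
\]
The integrand equals $\log B-\int_\eta^B\mathbf 1_{|z-z'|\le t}\,dt/t$. So if $\nu$ has total mass $0$, then
\[
-\langle\nu,\nu\rangle=\int_\eta^B\sum_\Delta\nu(\Delta)^2\,\frac{dt}t,\qquad
\langle\delta_c,\nu\rangle=-\int_\eta^B\nu(\{|z-c|\le t\})\,\frac{dt}t ,
\]
where $\Delta$ runs over the closed discs of radius $t$. Hence $-\langle\nu,\nu\rangle\ge0$, and by Cauchy--Schwarz
\begin{equation}\label{e:cs}
\langle\delta_c,\nu\rangle^2\le-\langle\nu,\nu\rangle\log(B/\eta).
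\end{equation}

\smallskip
\noindent\textbf{Step II: a comparison measure.}
Choose distinct $y_1,\dots,y_D\in\overline{\mathbb F}_p$ with $|f^{\circ m}(c)-y_i|=\max\{1,|f^{\circ m}(c)|\}$. This condition excludes at most one element of $\overline{\mathbb F}_p$. Let $\tau_i$ be the uniform probability measure on the roots of $f^{\circ m}-y_i$, counted with multiplicity. By \eqref{e:escape} these roots satisfy $|z|\le B$. Put $\tau:=\frac1D\sum_i\tau_i$, and let $\sigma$ be the uniform probability measure on $Z$.

The supremum norm on a disc is multiplicative, so
\[
\langle\delta_x,\tau_i\rangle=d^{-m}\log\sup_{|z-x|\le\eta}|f^{\circ m}(z)-y_i| .
\]
Evaluating at the center of the disc gives
\begin{equation}\label{e:ctau}
\langle\delta_c,\tau\rangle\ge d^{-m}\log^+|f^{\circ m}(c)|.
\end{equation}
In the same way $\langle\tau_j,\tau_i\rangle\ge d^{-m}\log|y_j-y_i|=0$ for $i\ne j$. Also $\langle\tau_i,\tau_i\rangle\ge\log\eta$. Therefore
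\begin{equation}\label{e:tautau}
\langle\tau,\tau\rangle\ge(\log\eta)/D .
\end{equation}

The map $f$ is $B^d$-Lipschitz on $\{|z|\le B\}$. If $x\in Z$ and $|z-x|\le\eta$, induction on $j\le m$ gives $|f^{\circ j}(z)-f^{\circ j}(x)|\le B^{dj}\eta\le1$ and $|f^{\circ j}(z)|\le B$. Therefore
\begin{equation}\label{e:sigmatau}
\langle\sigma,\tau\rangle\le d^{-m}\log B\le(\log B)/D .
\end{equation}

\smallskip
\noindent\textbf{Step III: summing over $S$.}
Define the non-negative numbers
\[
\mathcal E_w:=-\langle\sigma-\tau,\sigma-\tau\rangle,\qquad
\mathcal W_w:=\sum_{x\ne x'\in Z}\log^+\frac{\eta}{|x-x'|_w},
\]
where pairs are ordered. We have
\[
D^2\langle\sigma,\sigma\rangle=\sum_{x\ne x'}\log|x-x'|_w+\mathcal W_w+D\log\eta .
\]
Together with \eqref{e:tautau} and \eqref{e:sigmatau}, this gives
\[
\mathcal E_w+\frac{\mathcal W_w}{D^2}\le\frac{2\log(B/\eta)}D-\frac1{D^2}\sum_{x\ne x'}\log|x-x'|_w .
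\]
Sum over $w\in S$ and apply Lemma~\ref{l:integral}(3). For each $w\in S$ we obtain
\begin{equation}\label{e:energy}
\mathcal E_w=O\Big(\frac{\log D}D\Big),\qquad\mathcal W_w=O(D\log D).
\end{equation}
By \eqref{e:cs} it follows that $\langle\delta_c,\sigma-\tau\rangle\to0$. So \eqref{e:ctau} gives
\[
\liminf_{k\to\infty}\,\langle\delta_c,\sigma\rangle\ge G_w(c).
\]

\smallskip
\noindent\textbf{Step IV: the points near $c$.}
Put $n(t):=\#\{x\in Z:|x-c|_w\le t\}$. Then
\[
\frac1D\sum_{x\in Z}\log|x-c|_w=\langle\delta_c,\sigma\rangle-\frac1D\int_0^\eta n(t)\,\frac{dt}t .
\]
Two points counted by $n(t)$ are within distance $t$ of each other, so
\[
\int_0^\eta n(t)(n(t)-1)\,\frac{dt}t\le\mathcal W_w .
\]
By Lemma~\ref{l:integral}(1), $n(t)=0$ for $t<e^{-CN}$. Using $\eta\le1$, the inequality $n\le1+\sqrt{n(n-1)}$ and Cauchy--Schwarz, we get
\[
\frac1D\int_0^\eta n(t)\,\frac{dt}t\le\frac{CN}D+\frac{\sqrt{CN\,\mathcal W_w}}D .
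\]
This tends to $0$ by \eqref{e:energy} and \eqref{e:many}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pcf}]
Lemmas~\ref{l:integral}(2) and~\ref{l:key} give $\sum_{w\in S}G_w(c)\le0$. So $|f^{\circ j}(c)|_w\le B$ for all $j$ and all $w\in S$. For $w\notin S$ we have $|f^{\circ j}(c)|_w\le1$ by the choice of $S$. The orbit of $c$ therefore lies in $H^0(V,\mathcal O_V(Y))$ for one divisor $Y$ supported on $S$. This space is finite-dimensional over $\Fp$, hence finite.
\end{proof}

\section{Proof of Theorems~\ref{t:families}, \ref{t:generic} and~\ref{t:counter}}

\subsection{Proof of Theorem~\ref{t:families}}

We may enlarge $\K$ and assume that $f$ is monic of degree $d$. Since $\lambda$ is transcendental over $\Fp$, the abstract field $\overline\K$ carries a non-Archimedean absolute value $\|\cdot\|$ with $\|\lambda\|>1$. Let $\zeta$ be a root of $f$ with $\|\zeta\|$ maximal. The product of the non-zero roots is $\pm\lambda$, so $\|\zeta\|>1$. Moreover $\|f(z)\|=\|z\|^d$ when $\|z\|>\|\zeta\|$. By Theorem~\ref{t:pcf}, $f$ is non-linearizable as soon as some critical point $c$ satisfies
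\begin{equation}\label{e:goal}
\|f(c)\|>\|\zeta\| .
\end{equation}

(1) We use the standard argument for good reduction of postcritically finite polynomials; compare \cite{BIJL14}. The polynomial $g(z):=\zeta^{-d}f(\zeta z)$ is monic and integral for $\|\cdot\|$. Its reduction $\tilde g$ has $l\ge2$ distinct roots, since $0$ and $1$ are among them.

The multiplicity of each root of $\tilde g$ is the degree of $f$ on an open disc. Polynomials map open discs onto open discs, and these degrees multiply under composition. So each multiplicity is a product of integers less than $p$, and is prime to $p$. The same holds for $d$.

Thus $\tilde g'$ has $d-1$ zeros, of which only $d-l$ lie at roots of $\tilde g$, counted with multiplicity. Lifting one of the other zeros gives a critical point $c$ of $f$ with $\|g(c/\zeta)\|=1$. Then $\|f(c)\|=\|\zeta\|^d$, which proves \eqref{e:goal}.

(2) Here $f'(z)=f(z)/z$, so every cycle other than $\{0\}$ has multiplier $1$. By Proposition~\ref{p:count}, $f^{\circ q}$ is not linearizable, and so neither is $f$.

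(3) If $p\mid n$, this follows from (2). Otherwise $f=\lambda z+z^{n+1}$ has a critical point $c$ with $c^n=-\lambda/(n+1)$. Then $\|c\|=\|\zeta\|$ and $f(c)=n\lambda c/(n+1)$, so \eqref{e:goal} holds. \qed

\subsection{Proof of Theorem~\ref{t:generic}}

Here $\K$ is the original field. Solving $h\circ f=\lambda h$ recursively shows that $b_n$ is a polynomial in $a_1,\dots,a_{d-1}$. By rescaling, it is homogeneous of weight $n$ when $a_i$ has weight $i$, so its degree is at most $n$.

Apply Criterion~A(d) to $f^{\circ q}$. On each bounded subset of $\K^{d-1}$ we obtain a constant $C$ such that linearizability is equivalent to $|b_n|\le C^n$ for all $n$. So the linearizable locus is closed.

To see that it has empty interior we adapt an argument of P\'erez-Marco \cite{PM01}. Suppose $f_0$ is an interior point. Let $f_1:=\lambda z+z^2$ if $p$ is odd, and $f_1:=\lambda z+z^3$ if $p=2$. By Theorem~\ref{t:families}(3), $f_1$ is non-linearizable. Put $f_t:=f_0+t(f_1-f_0)$ and $\pi:=\lambda^q-1$. There are $j\ge0$ and $C$ such that $|b_n(f_t)|\le C^n$ for all $n$ and all $t\in\pi^j\Fp[\pi]$.

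Given $n$, choose $e$ with $n<p^e\le pn$. Take as nodes the $p^e$ elements $\pi^ju$, where $u\in\Fp[\pi]$ has degree less than $e$. For each node $t$, the product of the differences $t-t'$ over the other nodes $t'$ has $\pi$-adic order
\[
j(p^e-1)+\sum_{i=1}^{e-1}(p^{e-i}-1)\le(j+1)pn .
\]
Lagrange interpolation of $t\mapsto b_n(f_t)$ gives $|b_n(f_1)|\le C^n|\pi|^{-(j+1)pn}$. So $f_1$ is linearizable, a contradiction. \qed

\subsection{Proof of Theorem~\ref{t:counter}}

The examples are quotients of additive polynomials by groups of roots of unity. Such maps are known as subadditive polynomials \cite{Bri16}.

Take $(m,Q)=(2,p)$ if $p$ is odd, and $(m,Q)=(3,4)$ if $p=2$. Since $1/m\in\Zp$, the element $\omega:=\lambda^{1/m}$ lies in $\K$, and $|1-\omega|=|1-\lambda|$. Put
\[
g(z):=\omega z+z^Q,\qquad f(z):=z\big(\omega+z^{(Q-1)/m}\big)^m,
\]
so that $f(z^m)=g(z)^m$. The Carlitz logarithm
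\[
\ell(z):=\sum_{i\ge0}\frac{z^{Q^i}}{\prod_{j=1}^i(\omega-\omega^{Q^j})}
\]
satisfies $\ell\circ g=\omega\ell$, as one sees by comparing coefficients. Since $p\nmid Q^j-1$, each factor in the denominators has absolute value $|1-\lambda|$. So $\ell$ converges for $|z|<1$.

As $m\mid Q-1$, we have $\ell\in z\K[\![z^m]\!]$. Hence $\ell(z)^m=h(z^m)$ for a convergent series $h=z+\cdots$, and
\[
h(f(z^m))=\ell(g(z))^m=\lambda h(z^m).
\]
Thus $f$ is linearizable. It contains the monomial $2\omega z^{(p+1)/2}$ if $p$ is odd, and $\omega z^3$ if $p=2$. In both cases the degree is at least $2$ and prime to $p$. \qed

\end{document}
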